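# Class groups of unbounded $n$-rank in a fixed degree prime to $n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** A folklore conjecture says that, for all $n,d\ge2$, the $n$-rank of the class group is unbounded among number fields of degree $d$. It is classical when $n\mid d$. We prove the first cases in which $n$ and $d$ are coprime, and we do so for every $n$ and over every base field. For example, the $3$-rank is unbounded in degree $10$ and in the prime degree $1093$, and the $2$-rank is unbounded in degree $15$. For arbitrary $n$ and $d$, the conjecture holds in degree $d^k$ for all $k\ge 2n$.

## 1. Introduction

For a finite abelian group $A$, let $\operatorname{rk}_nA$ be the largest $r$ such that $(\mathbb Z/n)^r$ embeds in $A$. It does not increase on passing to subgroups or quotients. It equals the minimum of $\operatorname{rk}_{p^e}A$ over the prime powers $p^e\,\|\,n$. We write $\Delta_L$ for the absolute value of the discriminant of a number field $L$.

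**Conjecture** ([BG, Conjecture 1.2]; for $K=\mathbb Q$, [GL2, Conjecture 1.1]). *Let $K$ be a number field and $n,d\ge2$. Then $\operatorname{rk}_n\operatorname{Cl}(L)$ is unbounded as $L$ runs over the extensions of $K$ of degree $d$.*

Both references state that when $n$ and $d$ are coprime "there is not a single case" in which the conjecture is known. We solve the problem of finding such cases, for every $n$.

### Previous results

When $n\mid d$, the conjecture follows from genus theory, in the form given by Brumer [Br], Roquette–Zassenhaus [RZ] and Connell–Sussman [CS]. Up to a constant, the $n$-rank is at least the number of primes of $K$ all of whose ramification indices in $L$ are divisible by $n$. Such primes exist only if $n\mid d$. Smith's work [Sm] gives the case where $d=2$ and $n$ is any power of $2$. There are recent extensions of the Roquette–Zassenhaus bound [Ma, Wa], but to my knowledge none has produced a coprime case.

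For coprime $n$ and $d$, the known lower bounds are constants depending on $n$ and $d$. Over $\mathbb Q$, the following $n$-ranks are reached by infinitely many fields of degree $d$ (see [GL2] for a fuller list):

- $2$ when $d=2$, by Yamamoto [Ya];
- $\lfloor d/2\rfloor+1$ for all $d$, by Nakano [Na];
- $\left\lceil\lfloor\frac{d+1}2\rfloor+\frac d{n-1}-n\right\rceil$ when $d>(n-1)^2$, by Levin [Le].

For $(n,d)=(3,10)$ the last bound is $7$. Better constants are known for a few small pairs, such as the bound $11$ of Gillibert and Levin for $(n,d)=(2,3)$; see the account in [BSSS].

### New results

**Theorem A.** *Let $K$ be a number field and $n\ge2$. Let $d$ be a positive multiple of one of the following integers $d_0$:*

*(a) $d_0=\binom{m+2}{2}$, where $m\ge 3$ and $n$ divides $m/\gcd(m,2)$;*

*(b) $d_0=q^{2f+1}$, where $q$ is prime, $f\ge1$ and $q^f\equiv1\pmod n$;*

*(c) the prime $d_0=1093$, when $n=3$.*

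*Then the conjecture holds for $(K,n,d)$. More precisely, there are $c>0$ and infinitely many extensions $L/K$ of degree $d$ with*
$$\operatorname{rk}_n\operatorname{Cl}(L)\ \ge\ c\,\frac{\log\Delta_L}{\log\log\Delta_L}.$$

In every case $d_0$ is prime to $n$. In (a) this holds because $d_0=1+m(m+3)/2\equiv1\pmod n$. So for each $n$ the conjecture holds on a set of degrees prime to $n$ of positive density. Some examples are:

| $n$ | 2 | 3 | 4 | 5 | 6 | 7 |
|---|---|---|---|---|---|---|
| $d_0$ | 15, 27 | 10, 28, 32, 55, 1093 | 45, 125 | 21, 66 | 91 | 36 |

Brumer and Silverman [BS] asked whether $\operatorname{rk}_p\operatorname{Cl}(L)\ll\log\Delta_L/\log\log\Delta_L$ in each fixed degree. If so, the growth rate in Theorem A is best possible.

**Corollary B.** *For every number field $K$ and all $n,d\ge2$, the conjecture holds for $(K,n,d^k)$ whenever $k\ge2n$.*

Case (a) comes from an explicit inequality.

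**Theorem C.** *Let $m\ge3$ and $n=m/\gcd(m,2)$. Let $F/K$ be an extension of number fields of degree $m+2$ whose Galois closure has group $S_{m+2}$. Let $L$ be the fixed field of $S_2\times S_m$, so that $[L:K]=\binom{m+2}2$. Suppose that $s$ primes of $K$ factor in $F$ as $\mathfrak p^m\mathfrak q\mathfrak q'$, with $\mathfrak p,\mathfrak q,\mathfrak q'$ distinct primes. Then*
$$\operatorname{rk}_n\operatorname{Cl}(L)\ge s-2[L:\mathbb Q].$$

For example, let $t$ be a product of $s$ distinct odd primes such that $Y^3(Y-1)(Y-2)-t$ has Galois group $S_5$. Over $\mathbb Q_\ell$, for $\ell\mid t$, this polynomial is the product of an Eisenstein cubic and two linear factors. So if $\alpha,\beta$ are two of its roots, the class group of the degree $10$ field $\mathbb Q(\alpha+\beta,\alpha\beta)$ has $3$-rank at least $s-20$.

We do not prove the conjecture for all pairs $(n,d)$. In particular, we obtain nothing new for quadratic or cubic fields.

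### The method

The argument has a parallel in Derickx's study of $X_1(16)$ [De], which builds on [GL1]. He pulls back a torsion divisor, the difference of two cusps, to an ideal of the field of definition of a point. If this ideal is principal, he controls the units and compares Galois conjugates to descend to a smaller field, where the possibilities can be determined.

For comparison, consider the curve of unordered pairs $\{\alpha,\beta\}$ of roots of $Y^m(Y-1)(Y-2)=t$. The points $P_1=\{0,1\}$ and $P_2=\{0,2\}$ above $t=0$ play the role of the cusps, since
$$\operatorname{div}\frac{(\alpha-1)(\beta-1)}{(\alpha-2)(\beta-2)}=m(P_1-P_2).$$
At a point above $t=\ell_1\cdots\ell_s$, the divisor $P_1-P_2$ pulls back to a product $\mathfrak d_1\cdots\mathfrak d_s$, with $\mathfrak d_i$ supported above $\ell_i$. This is only one ideal class.

Our proof runs a descent on the factors $\mathfrak d_i$ separately. If $\prod\mathfrak d_i^{a_i}=(\gamma)$, then the cross-ratios $\gamma_{12}\gamma_{34}/\gamma_{13}\gamma_{24}$ of the conjugates of $\gamma$ are units. As in [RZ], units cost only a bounded amount of rank, so we may assume that the cross-ratios equal $1$. Then $\gamma_{12}\gamma_{13}/\gamma_{23}$ descends to the field generated by one root, and its valuations force $n\mid a_i$.

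Section 2 carries this out for an arbitrary Galois group. Section 3 produces fields with many suitable primes. Section 4 treats cases (a) and (b), and Section 5 treats case (c) by a mod $p$ version of the argument.

## 2. A lower bound for class groups

Let $N/K$ be a Galois extension of number fields with group $G$. Let $L$ be an intermediate field and put $X=\operatorname{Hom}_K(L,N)$. This is a transitive $G$-set of size $d=[L:K]$, and every transitive $G$-set arises in this way.

Let $v$ be a finite prime of $K$ and $w$ a prime of $N$ above it. We view $w$ as a valuation, normalized by $w(K^\times)=\mathbb Z$. Let $D_w\supseteq I_w$ be its decomposition and inertia groups. We use two standard facts.

- The extensions of $v$ to $L$ are the valuations $w\circ x$ with $x\in X$. Two embeddings give the same valuation exactly when they lie in the same $D_w$-orbit.
- The ramification index of $w\circ x$ over $v$ is the orbit length $|I_wx|$.

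Fix $n\ge 2$ and a homomorphism of $G$-modules $\partial:\mathbb Z[X]\to\Lambda$. Call $v$ **$n$-special** if, for some $w\mid v$, there is a $D_w$-invariant homomorphism $\psi:\Lambda\to\mathbb Q$ with the following properties.

- **(S1)** $|I_wx|\cdot\psi(\partial x)\in\mathbb Z$ for every $x\in X$.
- **(S2)** There is $z\in\mathbb Z[X]$ such that $I_w$ fixes $\partial z$ and $n$ divides the denominator of $\psi(\partial z)$ in lowest terms.

**Proposition 2.1.** *If $s$ primes of $K$ are $n$-special, then $\operatorname{rk}_n\operatorname{Cl}(L)\ge s-2[L:\mathbb Q]$.*

*Proof.* Let $S$ be the set of these primes. For each $v\in S$ choose $w_v,\psi_v,z_v$ as in the definition.

*Step 1: the ideals.* By (S1) and $D_{w_v}$-invariance, there is a fractional ideal $\mathfrak d_v$ of $L$, supported above $v$, whose valuation at $w_v\circ x$ is $\psi_v(\partial x)$ for every $x\in X$. By (S2), $\mathfrak d_v\ne(1)$. Let $W$ be the group of all $\gamma\in L^\times$ such that
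$$(\gamma)=\prod_{v\in S}\mathfrak d_v^{\,a_v(\gamma)}$$
for some integers $a_v(\gamma)$. These integers are unique. They define a homomorphism $a:W\to\mathbb Z^S$, and $\mathbb Z^S/a(W)$ embeds in $\operatorname{Cl}(L)$.

For $\gamma\in W$ and $z=\sum c_xx\in\mathbb Z[X]$, put $\gamma^z=\prod_x x(\gamma)^{c_x}\in N^\times$. For $g\in G$ and $v\in S$ we have
$$g(\gamma^z)=\gamma^{gz},\qquad w_v(\gamma^z)=a_v(\gamma)\,\psi_v(\partial z).\tag{1}$$

*Step 2: the units.* Let $r\in\ker\partial$ and $\gamma\in W$. The element $\gamma^r$ is a unit at every prime not above $S$. Since $\ker\partial$ is $G$-stable, (1) gives $w_v(g(\gamma^r))=0$ for all $g\in G$ and $v\in S$. Hence $\gamma^r\in\mathcal O_N^\times$.

Choose a basis $r_1,\dots,r_k$ of $\ker\partial$, where $k\le d$, and define
$$\rho:W\to(\mathcal O_N^\times)^k,\qquad\rho(\gamma)=(\gamma^{r_1},\dots,\gamma^{r_k}).$$
The roots of unity in $N$ form a cyclic group, so the torsion subgroup of $\rho(W)$ is generated by at most $k$ elements.

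The logarithmic embedding identifies $\rho(W)$ modulo torsion with a discrete subgroup of a real vector space. Its coordinates are the numbers $\log|\iota(\gamma^{r_j})|$ for $\iota:N\to\mathbb C$. They are fixed linear forms in the $[L:\mathbb Q]$ numbers $\log|\kappa(\gamma)|$ for $\kappa:L\to\mathbb C$. So this discrete subgroup lies in a subspace of dimension at most $[L:\mathbb Q]$, and its rank is at most $[L:\mathbb Q]$. Therefore $\rho(W)$ is generated by at most $2[L:\mathbb Q]$ elements.

*Step 3: descent.* Suppose that $\rho(\gamma)=1$, and let $v\in S$. For $g\in I_{w_v}$ we have $gz_v-z_v\in\ker\partial$, so $g(\gamma^{z_v})=\gamma^{z_v}$. Thus $\gamma^{z_v}$ lies in the inertia field of $w_v$, on which $w_v$ takes integer values. By (1), $a_v(\gamma)\psi_v(\partial z_v)\in\mathbb Z$. By (S2), $n\mid a_v(\gamma)$.

It follows that the image $\overline W$ of $W$ in $(\mathbb Z/n)^S$ is a quotient of $\rho(W)$. It is therefore generated by at most $2[L:\mathbb Q]$ elements. By Smith normal form, $(\mathbb Z/n)^S/\overline W$ has $n$-rank at least $s-2[L:\mathbb Q]$. This group is a quotient of the subgroup $\mathbb Z^S/a(W)$ of $\operatorname{Cl}(L)$. ∎

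**Remark 2.2.** Take $\Lambda=\mathbb Z$, let $\partial$ be the degree map, and let $\psi(1)=1/n$. A prime is then $n$-special if $n$ divides all its ramification indices in $L$. This recovers the classical bound of [RZ, CS], up to the constant.

The new cases come from the incidence map of a graph.

**Lemma 2.3.** *Suppose that $G$ acts on a finite simple graph with vertex set $\Omega$, and that $X$ is isomorphic as a $G$-set to its set of edges. Define $\partial:\mathbb Z[X]\to\mathbb Z[\Omega]$ by $\partial\{i,j\}=[i]+[j]$. Let $\{a,b\}$ be an edge such that $D_w$ fixes both $a$ and $b$. Assume that every other edge containing $a$ or $b$ has an $I_w$-orbit of length $m$. Define*
$$\psi([a])=\frac1m,\qquad\psi([b])=-\frac1m,\qquad\psi([i])=0\quad(i\ne a,b).$$
*Then $\psi$ is $D_w$-invariant and satisfies (S1).*

*Proof.* Invariance is clear. We have $\psi(\partial x)=0$ unless $x$ contains exactly one of $a$ and $b$. In that case $\psi(\partial x)=\pm1/m$ and $|I_wx|=m$. ∎

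**Proof of Theorem C.** Let $N$ be the Galois closure of $F/K$. Then $X$ is the set of edges of the complete graph on $\Omega=\operatorname{Hom}_K(F,N)$.

Suppose that $v$ factors as $\mathfrak p^m\mathfrak q\mathfrak q'$. All three residue degrees are $1$, because $[F:K]=m+2$. So $D_w$ fixes two vertices $a,b$, and $I_w$ is transitive on the other $m$. Lemma 2.3 applies.

Choose distinct vertices $i,j\notin\{a,b\}$ and put
$$z=\{a,i\}+\{a,j\}-\{i,j\}.$$
Then $\partial z=2[a]$ is fixed by $I_w$, and $\psi(\partial z)=2/m$ has denominator $n$. So $v$ is $n$-special, and Proposition 2.1 gives the result. ∎

## 3. Specializations with prescribed ramification

An extension $\mathcal N/K(t)$ is *regular* if $K$ is algebraically closed in $\mathcal N$. A regular Galois extension of $\mathbb Q(t)$ gives one of $K(t)$, with the same group, for every number field $K$. By a *geometric inertia group* we mean an inertia group of $\mathcal N\overline K/\overline K(t)$. These groups are cyclic, are permuted by conjugation, and generate the Galois group.

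The next lemma is a quantitative form of the known description of inertia in specializations (compare [Bec]). We include a proof.

**Lemma 3.1.** *Let $\mathcal N/K(t)$ be a finite regular Galois extension with group $G$. Let $J_1,\dots,J_k$ be subgroups of geometric inertia groups. There is a constant $C$ such that, for every sufficiently large $s$, there is a Galois extension $N/K$ with group $G$ satisfying:*

1. *$\log\Delta_N\le Cs\log s$;*
2. *for each $i$, at least $s$ primes $v$ of $K$ have $D_w=I_w=J_i$ for some $w\mid v$.*

*Proof.* After a change of coordinate, assume that $\infty$ is not a branch point. Choose a primitive element $\theta$ of $\mathcal N/K(t)$ that is integral over $\mathcal O_K[t]$. Let $P(t,Y)$ be its minimal polynomial and $\delta(t)$ the discriminant of $P$. For $g\in G$, write
$$\delta(t)\,g(\theta)=Q_g(t,\theta),\qquad Q_g\in\mathcal O_K[t,Y].$$

Call $t_0\in\mathbb Z$ *good* if $P(t_0,Y)$ is irreducible over $K$. For good $t_0$, let $N=K(\theta_0)$, where $\theta_0$ is a root of $P(t_0,Y)$. Then $N/K$ is Galois with group $G$, acting by $\delta(t_0)g(\theta_0)=Q_g(t_0,\theta_0)$. By the quantitative Hilbert irreducibility theorem [Se, §§3.2–3.4], only $O(T^{1/2}\log T)$ integers in $[1,T]$ are not good.

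Fix $J=J_i$, of order $h$. It lies in a geometric inertia group of some order $e$, at a point above some $b\in\overline K$. Completion at that point embeds $\mathcal N$ in $\overline K((\xi))$, with $t=b+\xi^e$. The elements of $J$ are the automorphisms $g_\zeta$ induced by $\xi\mapsto\zeta\xi$, for $\zeta\in\mu_h$.

The element $\theta$ becomes an algebraic power series $\theta(\xi)$. By Eisenstein's theorem, its coefficients lie in $\mathcal O_E[1/B]$ for some number field $E\supseteq K$ and some integer $B\ge1$. Enlarge $E$ and $B$ so that this ring also contains $b$, $1/e$ and $\mu_e$, and so that the same $E$ and $B$ serve for all $i$.

Let $\ell\nmid B$ be a prime that splits completely in $E$. Fix an embedding $E\to\mathbb Q_\ell$, and let $v$ be the resulting prime of $K$. Suppose that $t_0$ is good and
$$t_0\equiv b+\ell^{e/h}\pmod{\ell^{e/h+1}}.\tag{2}$$
By Hensel's lemma, $t_0-b=\pi^{e/h}$ for a uniformizer $\pi$ of $\mathbb Q_\ell$. Put $\xi_0=\pi^{1/h}$. The extension $\mathbb Q_\ell(\xi_0)/\mathbb Q_\ell$ is totally ramified and Galois with group $\mu_h$.

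The series $\theta(\xi)$ converges at $\xi_0$ to a root of $P(t_0,Y)$. So $\theta_0\mapsto\theta(\xi_0)$ embeds $N$ in $\mathbb Q_\ell(\xi_0)$ and defines a prime $w\mid v$. Evaluate the identity
$$\delta(b+\xi^e)\,\theta(\zeta\xi)=Q_{g_\zeta}(b+\xi^e,\theta(\xi))$$
at $\xi_0$. It shows that the automorphism $\xi_0\mapsto\zeta\xi_0$ restricts to $g_\zeta$ on $N$. Hence $D_w=I_w=J$.

Now take the first $ks$ such primes $\ell$, and assign $s$ of them to each $J_i$. By Chebotarev's theorem they are all $O(s\log s)$. The congruences (2) define one residue class modulo an integer $M$ with $\log M=O(s\log s)$. This class has $M^2$ members in $[1,M^3]$, and only $O(M^{3/2}\log M)$ of them are not good. So for large $s$ it contains a good $t_0\in[1,M^3]$.

The relative discriminant of $N/K$ divides $\delta(t_0)$. Hence $\log\Delta_N=O(\log M)=O(s\log s)$. ∎

We will prove the following statement in each case of Theorem A.

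> $(\ast)$ There is a constant $C$ such that, for every sufficiently large $s$, some extension $L/K$ of degree $d_0$ satisfies $\operatorname{rk}_n\operatorname{Cl}(L)\ge s-C$ and $\log\Delta_L\le Cs\log s$.

The field $L$ will always be a subfield of a field $N$ from Lemma 3.1. The discriminant bound then follows from $\Delta_L\le\Delta_N$.

## 4. Proof of $(\ast)$ in cases (a) and (b)

### Case (a)

Let $\varphi(Y)=Y^m(Y-1)(Y-2)$. Its derivative is $Y^{m-1}$ times a quadratic. By Rolle's theorem, the quadratic has one root in $(0,1)$, where $\varphi>0$, and one in $(1,2)$, where $\varphi<0$. So $\varphi$ has exactly three finite critical values. Its geometric monodromy group $G\subseteq S_{m+2}$ is transitive, and is generated by three inertia generators: an $m$-cycle $\sigma$ and two transpositions.

By transitivity, one of the transpositions exchanges a point in the support of $\sigma$ with a point outside it. Its conjugates under $\langle\sigma\rangle$ generate a full point stabilizer $S_{m+1}$. Since $G$ is transitive, $G=S_{m+2}$.

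The splitting field of $\varphi(Y)-t$ over $K(t)$ is therefore regular with group $S_{m+2}$. Apply Lemma 3.1 with $J_1=\langle\sigma\rangle$. In $F=N^{S_{m+1}}$, at least $s$ primes of $K$ factor as $\mathfrak p^m\mathfrak q\mathfrak q'$. Theorem C gives $(\ast)$ for the integer $m/\gcd(m,2)$, and hence for its divisor $n$. ∎

### Case (b)

Let $V=\mathbb F_{q^f}$, and let $V^*$ be its dual over $\mathbb F_q$. Let $\mu_n\subseteq V^\times$ be the subgroup of order $n$. Let $G$ be the group of all maps of $V\times\mathbb F_q$ of the form
$$(y,u)\mapsto(\zeta y+\alpha,\ u+\lambda(y)+c),\qquad\zeta\in\mu_n,\ \alpha\in V,\ \lambda\in V^*,\ c\in\mathbb F_q.$$
Thus $G=(V\times\mathbb F_q)\rtimes(V^*\rtimes\mu_n)$, and $|G|=q^{2f+1}n$.

*The fields.* Every finite abelian group is the group of a regular Galois extension of $\mathbb Q(t)$. If a finite group $H$ has this property, so does $A\rtimes H$ for every finite $H$-module $A$ [Se, §4.2]. So $G$ has such a realization, and we fix one.

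Let $p^e\,\|\,n$. The geometric inertia groups generate $G$, so one of them surjects onto the cyclic quotient of $\mu_n$ of order $p^e$. It therefore contains a subgroup of order $p^e$, which is a Sylow subgroup of $G$. By Sylow's theorem,
$$J_p=\{(y,u)\mapsto(\zeta y,u):\zeta^{p^e}=1\}$$
also lies in a geometric inertia group. Let $N$ be given by Lemma 3.1 for the family $(J_p)_{p\mid n}$.

*The graph.* Its vertices are the points of $V\times\mathbb F_q$ and the affine hyperplanes
$$H_{\lambda,c}=\{(y,u):u=\lambda(y)+c\}.$$
Join each point to the $q^f$ such hyperplanes that contain it. There are $q^{2f+1}$ edges. The translations are transitive on points, and the maps $(y,u)\mapsto(y,u+\lambda(y))$ are transitive on the hyperplanes $H_{\lambda,0}$ through the origin. So $G$ is transitive on edges. Let $L\subseteq N$ be the fixed field of the stabilizer of an edge. Then $[L:K]=q^{2f+1}$.

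*The special primes.* Suppose that $D_w=I_w=J_p$. This group fixes the adjacent vertices $a=(0,0)$ and $b=H_{0,0}$. It acts freely on the other neighbours $(y,0)$ of $b$. It also acts freely on the other neighbours $H_{\lambda,0}$ of $a$, because $(\zeta-1)V=V$ for $\zeta\ne1$. So Lemma 2.3 applies with $m=p^e$.

Choose $y_0\in V$ and $\lambda\in V^*$ with $\lambda(y_0)=-1$. Put $a'=(y_0,0)$, $b'=H_{\lambda,1}$ and $a''=(0,1)$. Then $a,b,a',b',a''$ is a path. Let
$$z=\{a,b\}-\{b,a'\}+\{a',b'\}-\{b',a''\}.$$
Then $\partial z=[a]-[a'']$ is fixed by $J_p$, and $\psi(\partial z)=p^{-e}$. So the prime of $K$ below $w$ is $p^e$-special.

Proposition 2.1 gives $\operatorname{rk}_{p^e}\operatorname{Cl}(L)\ge s-2[L:\mathbb Q]$ for every $p^e\,\|\,n$. This proves $(\ast)$. ∎

## 5. Proof of $(\ast)$ in the prime degree 1093

We use the action of $\operatorname{PGL}_7(\mathbb F_3)$ on the $(3^7-1)/2=1093$ points of $\mathbb P^6(\mathbb F_3)$. Here the useful submodule of the permutation module exists only modulo $3$, so we need a variant of Proposition 2.1.

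### 5.1. A mod $p$ lower bound

Keep the notation $N,G,L,X,d$ of Section 2. Let $p$ be an odd prime, and let $M$ be the $G$-module of functions $X\to\mathbb F_p$.

**Proposition 5.1.** *Let $U\subseteq M$ be a $G$-submodule, and let $\sigma\in G$ satisfy*
$$U\cap(\sigma-1)M\ne(\sigma-1)U.\tag{3}$$
*Suppose that $s$ finite primes $v$ of $K$ have $D_w=I_w=\langle\sigma\rangle$ for some $w\mid v$. Then $\operatorname{rk}_p\operatorname{Cl}(L)\ge s-2[L:\mathbb Q]$.*

*Proof.* For each finite prime $v$, let $\mathcal I_v$ be the inertia subgroup of the absolute Galois group of $K_v$. Put
$$\mathcal L_v=\ker\big(H^1(K_v,U)\to H^1(\mathcal I_v,M)\big).$$
This contains the unramified subgroup $H^1_{\rm ur}(K_v,U)$, which has the same order as $H^0(K_v,U)$. If $v$ is unramified in $N$, then $\mathcal L_v=H^1_{\rm ur}(K_v,U)$, because $\operatorname{Hom}(\mathcal I_v,U)\to\operatorname{Hom}(\mathcal I_v,M)$ is injective. For infinite $v$, put $\mathcal L_v=H^1(K_v,U)=0$.

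Let $v$ be one of the $s$ given primes. By (3), there is $\mu\in M$ such that $u=(\sigma-1)\mu$ lies in $U$ but not in $(\sigma-1)U$. The cocycle $g\mapsto g\mu-\mu$ on $\langle\sigma\rangle$ takes values in $U$. Its inflation to the absolute Galois group of $K_v$ is a coboundary in $M$, so it defines a class in $\mathcal L_v$. This class is ramified, since $\mathcal I_v$ surjects onto $\langle\sigma\rangle$ and $u\notin(\sigma-1)U$. Hence $|\mathcal L_v|\ge p\,|H^0(K_v,U)|$.

Let $\operatorname{Sel}\subseteq H^1(K,U)$ be the group of classes whose localizations lie in $\mathcal L_v$ for all $v$. Let $U'=\operatorname{Hom}(U,\mu_p)$, and let $\operatorname{Sel}'\subseteq H^1(K,U')$ be defined by the annihilators of the $\mathcal L_v$ under local duality. The Greenberg–Wiles formula [NSW, Theorem 8.7.9] states that
$$\frac{|\operatorname{Sel}|}{|\operatorname{Sel}'|}=\frac{|H^0(K,U)|}{|H^0(K,U')|}\prod_v\frac{|\mathcal L_v|}{|H^0(K_v,U)|}.$$
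Every finite prime contributes a factor at least $1$, and $s$ of them contribute at least $p$. Each infinite place contributes at least $|U|^{-1}$. So
$$\dim\operatorname{Sel}\ge s-\dim U-[K:\mathbb Q]\dim U.$$
The kernel of $H^1(K,U)\to H^1(K,M)$ is a quotient of $H^0(K,M/U)$, so it has dimension at most $d-\dim U$. The image of $\operatorname{Sel}$ in $H^1(K,M)$ therefore has dimension at least
$$s-d-[K:\mathbb Q]\dim U\ \ge\ s-2[L:\mathbb Q].$$

Every class in this image is trivial on all inertia groups at finite primes. Shapiro's isomorphism
$$H^1(K,M)\cong\operatorname{Hom}(\operatorname{Gal}(\overline K/L),\mathbb F_p)$$
is restriction followed by evaluation at the inclusion $L\subseteq N$. It therefore sends these classes to characters unramified at all finite primes of $L$. They are also unramified at infinity, since $p$ is odd. By class field theory they are characters of $\operatorname{Cl}(L)$. ∎

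### 5.2. A regular extension with group $\operatorname{PGL}_7(\mathbb F_3)$

Let $V=\mathbb F_3^7$ and $G=\operatorname{GL}(V)/\{\pm1\}\cong\operatorname{SL}_7(\mathbb F_3)$. This group has trivial centre.

**Lemma 5.2.** *There is a regular Galois extension of $\mathbb Q(t)$ with group $G$ in which some geometric inertia group contains the image of a unipotent matrix with Jordan blocks of sizes $2,2,1,1,1$.*

The construction is of the type introduced by Belyi [Bel]. The uniqueness argument is Levelt's (see [BH, Theorem 3.5]). We use two published results.

**Rigidity** ([Vö, Chapter 3]; [Se, §8.2]). Let $C_1,C_2,C_3$ be nontrivial conjugacy classes of a finite group $G$ with trivial centre. Assume that the generating triples in $C_1\times C_2\times C_3$ with product $1$ form exactly one conjugation orbit. Let $\{b_1,b_2,b_3\}\subset\overline{\mathbb Q}$ be a Galois-stable set of three points, and let $\chi$ be the cyclotomic character. Assume that $C_i=C_j^{\chi(\tau)}$ whenever $\tau\in\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$ sends $b_i$ to $b_j$. Then $G$ is the group of a regular Galois extension of $\mathbb Q(t)$ whose geometric inertia groups above $b_i$ are generated by elements of $C_i$.

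**McLaughlin's theorem** [Mc]. For an odd prime $p$, an irreducible subgroup of $\operatorname{SL}_k(\mathbb F_p)$ generated by transvections is either $\operatorname{SL}_k(\mathbb F_p)$ or a symplectic group. The second case requires $k$ to be even.

*Proof of Lemma 5.2.* Let $A$ and $B$ be the companion matrices of the coprime polynomials
$$f_A=(T-1)^5(T^2+T-1),\qquad f_B=(T+1)^5(T^2-T-1)$$
over $\mathbb F_3$. Since $f_B(T)=-f_A(-T)$, the matrix $B$ is conjugate to $-A$. The matrix $A-B$ has rank one, and $R=A^{-1}B$ has determinant $-1$. So
$$R(x)=x+\lambda(x)a$$
for a vector $a$ and a linear form $\lambda$ with $\lambda(a)=-2=1$. In particular $R^2=1$.

Let $C_1,C_2,C_3$ be the classes in $G$ of $A,R,B^{-1}$. These three matrices have product $1$.

*Generation.* The group $\Gamma=\langle A,B\rangle$ is irreducible. Indeed, let $V'$ be a nonzero proper invariant subspace. As $A-B$ has rank one, it vanishes on $V'$ or on $V/V'$. In either case $f_A$ and $f_B$ would have a common factor.

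We next find a transvection in $\Gamma$. From $f_A$ we read off $\operatorname{tr}A=5-1=1$ and $\operatorname{tr}A^{-1}=5+1=0$. Thus $\operatorname{tr}B=-1$ and $\operatorname{tr}B^{-1}=0$. Taking traces in $B=AR$ and $B^{-1}=RA^{-1}$ gives
$$\lambda(Aa)=1,\qquad\lambda(A^{-1}a)=0.$$
Put $a'=Aa$, $\lambda'=\lambda\circ A^{-1}$ and $R'=ARA^{-1}$, so that $R'(x)=x+\lambda'(x)a'$. Then
$$\lambda(a)=\lambda(a')=\lambda'(a')=1,\qquad\lambda'(a)=0.$$
Hence $a,a'$ are independent and $V=\langle a,a'\rangle\oplus(\ker\lambda\cap\ker\lambda')$. The product $RR'$ is the identity on the second summand. It sends $a$ to $-a$ and $a'$ to $-a'-a$. So $(RR')^2$ is a transvection.

Let $\Gamma_0$ be the normal subgroup generated by all transvections in $\Gamma$. By Clifford's theorem, $V$ is a direct sum of irreducible $\Gamma_0$-modules of equal dimension, which must be $1$ or $7$. A transvection is not diagonalizable, so the dimension is $7$. McLaughlin's theorem gives $\Gamma_0=\operatorname{SL}_7(\mathbb F_3)$. Thus our triple generates $G$.

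*Uniqueness.* Let $g_i\in C_i$ satisfy $g_1g_2g_3=1$. Lift $g_1$ and $g_2$ to conjugates $A_1$ of $A$ and $R_1$ of $R$. Then $B_1=A_1R_1$ is conjugate to $B$ or to $-B$. Since $\det B_1=\det B\ne\det(-B)$, it is conjugate to $B$.

The subspace $H=\ker(A_1-B_1)$ is a hyperplane. Choose a nonzero vector $e\in\bigcap_{i=0}^5A_1^{-i}H$. Then $A_1^ie=B_1^ie$ for $0\le i\le6$. If these seven vectors were dependent, the first six would span a nonzero $A_1$-stable subspace of $H$. On it we would have $A_1=B_1$, contrary to the coprimality of $f_A$ and $f_B$. So the seven vectors form a basis. In this basis $A_1$ and $B_1$ are the companion matrices $A$ and $B$. Hence $(g_1,g_2,g_3)$ is conjugate to our triple.

*Rationality.* Over $\mathbb F_3$ we have $T^4+1=(T^2+T-1)(T^2-T-1)$. So $A$ is conjugate to the direct sum of a unipotent Jordan block of size $5$ and a matrix with eigenvalues $\eta,\eta^3$, where $\eta$ has order $8$.

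Let $k$ be prime to $6$. Then $A^k$ is conjugate to $A$ if $k\equiv1,3\pmod8$, and to $A^{-1}$ if $k\equiv5,7\pmod8$. Also $C_3=C_1^{-1}$ and $C_2^k=C_2$. An automorphism $\tau$ fixes $\sqrt{-2}$ exactly when $\chi(\tau)\equiv1,3\pmod8$. So the rigidity theorem applies with
$$(b_1,b_2,b_3)=(\sqrt{-2},\,0,\,-\sqrt{-2}).$$

Finally, $A^{24}$ is trivial on the two-dimensional summand. On the Jordan block $1+\nu$ it equals $(1+\nu^3)^8=1-\nu^3$. The matrix $\nu^3$ has rank $2$ and square zero. So $A^{24}$ has Jordan blocks of sizes $2,2,1,1,1$. ∎

### 5.3. The submodule of quadratic forms

Let $X=\mathbb P^6(\mathbb F_3)$, and let $\sigma$ be the element of order $3$ given by Lemma 5.2. A quadratic form on $V$ takes the same value at $x$ and $-x$, so it defines a function on $X$. Distinct forms give distinct functions, because their degree in each variable is less than $3$. The quadratic forms thus make up a $G$-submodule $U\subseteq M$.

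Choose a basis $x_1,x_2,y_1,y_2,z_1,z_2,z_3$ of the linear forms such that $\sigma y_i=y_i+x_i$ and $\sigma$ fixes the $x_i$ and $z_j$. Put
$$u=x_1y_2-x_2y_1\in U.$$

The function $u$ is $\sigma$-invariant. It vanishes at the fixed points of $\sigma$ on $X$, since these satisfy $x_1=x_2=0$. It is therefore a linear combination of indicator functions of orbits of length $3$. So
$$u\in(1+\sigma+\sigma^2)M=(\sigma-1)^2M\subseteq(\sigma-1)M.$$

On the other hand, in every element of $(\sigma-1)U$ the coefficients of $x_1y_2$ and $x_2y_1$ are equal. Indeed, the only monomial that contributes to either is $y_1y_2$, and
$$(\sigma-1)(y_1y_2)=x_1y_2+x_2y_1+x_1x_2.$$
Hence $u\notin(\sigma-1)U$, and (3) holds.

Apply Lemma 3.1 to the extension of Lemma 5.2, with $J_1=\langle\sigma\rangle$. Let $L$ be the fixed field of the stabilizer of a point of $X$. Then $[L:K]=1093$, and Proposition 5.1 gives $(\ast)$ in case (c). ∎

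## 6. Proofs of Theorem A and Corollary B

We use a consequence of class field theory. If $L'/L$ is totally ramified at some finite prime, then $L'$ meets the Hilbert class field of $L$ only in $L$. The norm $\operatorname{Cl}(L')\to\operatorname{Cl}(L)$ is then surjective.

**Proof of Theorem A.** Write $d=jd_0$, and let $L$ be given by $(\ast)$. Choose a prime $\ell$ dividing $\Delta_L+1$. It is unramified in $L$, so $Y^j-\ell$ is Eisenstein at every prime above $\ell$. Hence $L'=L(\ell^{1/j})$ has degree $d$ over $K$, and
$$\operatorname{rk}_n\operatorname{Cl}(L')\ge\operatorname{rk}_n\operatorname{Cl}(L)\ge s-C.$$
Moreover $\Delta_{L'}\le\Delta_L^{\,j}\,(j^j\ell^{j-1})^{[L:\mathbb Q]}$, so $\log\Delta_{L'}=O(s\log s)$.

As $s\to\infty$ the ranks tend to infinity. So we obtain infinitely many fields, and $\Delta_{L'}\to\infty$. Since $x/\log x$ is increasing for large $x$, we have $\log\Delta_{L'}/\log\log\Delta_{L'}=O(s)$. The stated inequality follows. ∎

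**Proof of Corollary B.** Fix $r\ge1$. Choose a prime $q\mid d$, and write $n=q^en'$ with $q\nmid n'$.

If $n'>1$, let $f\le n'-1$ be the order of $q$ modulo $n'$. Theorem A(b) gives an extension $L_1/K$ of degree $q^{2f+1}$ with $\operatorname{rk}_{n'}\operatorname{Cl}(L_1)\ge r$. If $n'=1$, take $L_1=K$.

Since $k\ge2n\ge2n'+e$, the number $j=d^k/[L_1:K]$ is an integer divisible by $q^e$. Let $a$ be a product of $r+2d^k[K:\mathbb Q]$ distinct primes unramified in $L_1$, and put $L=L_1(a^{1/j})$. Then $[L:K]=d^k$, and $L/L_1$ is totally ramified at every prime dividing $a$.

If $n'>1$, surjectivity of the norm gives $\operatorname{rk}_{n'}\operatorname{Cl}(L)\ge r$. If $e>0$, Proposition 2.1 and Remark 2.2, applied to $L/L_1$, give $\operatorname{rk}_{q^e}\operatorname{Cl}(L)\ge r$. Hence $\operatorname{rk}_n\operatorname{Cl}(L)\ge r$. ∎
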